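\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\DeclareMathOperator{\Tr}{Tr}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}
\title[Itinerant ferromagnetism at positive temperature]{Itinerant ferromagnetism at positive temperature via the interchange process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a system of mobile electrons with rotation invariant on-site interactions has a spontaneous magnetisation at all low enough positive temperatures, in every dimension $d\ge3$. The system is the multi-orbital Hubbard model of Li, Lieb and Wu, in an explicit range of parameters. Its bands are partially filled, and no interaction couples spins at different sites. The main new tool is an ordering theorem for cycle-weighted interchange processes which allows arbitrary rare defects.
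\end{abstract}

\maketitle

\section{Introduction}

In a ferromagnetic metal the magnetic moment is carried by electrons which travel through the crystal. The forces between them prefer no direction of the spin and, to a first approximation, act only between electrons on the same atom. Yet below a certain temperature the spins agree on a direction over macroscopic distances. The purpose of this paper is to prove that this happens in a lattice model of such electrons.

Heisenberg's model sidesteps the motion: it puts one spin at each site and postulates a coupling between neighbours. Even so, it resisted analysis for a long time, because reflection positivity, which settles the antiferromagnet \cite{DLS78}, does not apply to it. Powers \cite{P76}, Conlon and Solovej \cite{CS91} and T\'oth \cite{Toth} turned the problem into one about the interchange process, with a permutation having $\alpha$ cycles given the weight $2^{\alpha}$. Alon and Kozma \cite{AK} decomposed the relevant class functions into characters, obtained a closed formula for the magnetisation on the complete graph, and put forward the transition in dimension $d\ge3$ as the central question. Spontaneous magnetisation at low temperature was recently proved in preprints of OpenAI \cite{O1,O2,O3}, using T\'oth's cycles and stable polynomials. That work makes it reasonable to return to the problem for which Heisenberg's model was a substitute.

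For moving electrons there is a rich rigorous theory of ferromagnetic \emph{ground states}. It includes Nagaoka's theorem on a single vacancy \cite{N66}, Lieb's ferrimagnets \cite{L89}, the flat and nearly flat bands of Mielke \cite{M91} and Tasaki \cite{T95}, and the metallic examples of Tanaka and Tasaki \cite{TT16}. See \cite{L93,T20} for surveys and \cite{FU05} for the role of Hund's rule. Li, Lieb and Wu \cite{LLW14} found a multi-orbital Hubbard model whose ground states are fully polarised throughout a wide range of densities.

Much less is known at positive temperature. Aizenman and Lieb \cite{AL90} showed that certain itinerant systems respond to a field more strongly than free spins do, but this does not give order at zero field. The planar version of the model of \cite{LLW14} was simulated in \cite{XLW15}. We know of no earlier proof of spontaneous magnetisation at positive temperature for itinerant electrons with rotation invariant interactions.

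\subsection{The electrons}\label{subsec:electrons}

Let $\Lambda=\{1,\dotsc,L\}^d$. Every site $x$ has $d$ \emph{orbitals} $(x,i)$, $1\le i\le d$, which one may think of as the $p_x$, $p_y$ and $p_z$ orbitals of an atom. An electron in the $i$th orbital hops in the direction $e_i$. The repulsion inside an orbital is infinite, i.e.\ we work in the subspace of the fermionic Fock space in which no orbital holds two electrons, and compress all operators to it. Write $c_{xi\sigma}$ for the annihilation operators, $\sigma\in\{\uparrow,\downarrow\}$, and $n_{xi}$ and $\mathbf S_{xi}$ for the number and the spin of the electrons in an orbital. The Hamiltonian of \cite{LLW14}, with free boundary conditions, is
\begin{align*}
H={}&-\sum_{x,i,\sigma}\big(c^*_{xi\sigma}c_{x+e_i,i\sigma}+c^*_{x+e_i,i\sigma}c_{xi\sigma}\big)-\mu\cN\\
&+\sum_x\sum_{i<j}\Big(Vn_{xi}n_{xj}-J\big(\mathbf S_{xi}\cdot\mathbf S_{xj}-\tfrac14n_{xi}n_{xj}\big)\Big),
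\end{align*}
where $\cN=\sum n_{xi}$ and $J>0$ is Hund's coupling. It commutes with all rotations of the spins. Without the hopping the sites would be independent, so any order must be produced by the motion.

Let $M=2\sum S^z_{xi}$ and $Z=\Tr e^{-\beta H}$. The pressure, the \emph{spontaneous magnetisation} and the density are
\begin{gather*}
p(\beta,h)=\lim_{L\to\infty}\frac{\log\Tr e^{-\beta(H-hM)}}{\beta L^d},\qquad
m^*(\beta)=\lim_{h\downarrow0}\frac{p(\beta,h)-p(\beta,0)}h,\\
\rho(\beta)=\liminf_{L\to\infty}\frac{\Tr\cN e^{-\beta H}}{ZL^d}.
\end{gather*}
By the general theory of lattice systems \cite{S93}, the first two limits exist, $m^*(\beta)$ is the magnetisation of a translation invariant equilibrium state at zero field, and $m^*(\beta)=0$ for small $\beta$.

Some condition on the parameters is needed, since electrons in a full band cannot move and an empty band has no electrons. Let
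\[
e(\mu)=\frac1\pi\int_0^\pi\min(0,-2\cos\theta-\mu)\,d\theta
\]
be the ground state energy per site of a chain of free spinless fermions. Put $W_+=(d-1)\max(V+J/4,0)$ and $W_-=(d-1)\min(V,0)$. Our condition is
\begin{equation}\label{eq:condition}
e(\mu-W_+)<\min(0,W_--\mu).
\end{equation}
It ensures that a partially filled line of orbitals has lower energy than an empty or a full one, whatever the other lines do.

\begin{thm}\label{thm:main}
Let $d\ge3$ and $J>0$, and assume (\ref{eq:condition}). Then there is a $c>0$ such that, for all sufficiently large $\beta$,
\[
c\le\rho(\beta)\le d-c\qquad\text{and}\qquad m^*(\beta)\ge\rho(\beta)-\beta^{-1/3}>0.
\]
If $V=0$ then $\rho(\beta)\to\frac d\pi\arccos(-\mu/2)$ as $\beta\to\infty$.
\end{thm}

Thus the model has a ferromagnetic phase transition, and at low temperature nearly all the electrons point the same way. For every $\mu\in(-2,2)$ condition (\ref{eq:condition}) holds once $J$ and $|V|$ are small, so every limiting density in $(0,d)$ occurs, and an arbitrarily weak Hund's coupling suffices. The coupling need not be weak, though. For $d=3$ and $V=\mu=0$ the condition reads $J<4$, which is the width of the band.

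Let us be clear about what is not proved. We use the infinite repulsion and the absence of sideways hopping to remove the fermionic signs, so the theorem does not cover the one-band Hubbard model. We do not show that the transition happens at a single temperature. Finally, $m^*$ is what \cite{AK} calls the residual magnetisation. We do not bound the squared magnetisation of a finite box at zero field.

\subsection{Interchange circuits}\label{subsec:circuits}

Given the motion of the electrons in imaginary time, their spins perform a weighted interchange process on a graph which changes with time. This graph is disconnected at every instant, it is correlated with the spins, and in some places it is very badly behaved. We will deduce theorem \ref{thm:main} from a result about such processes in which no electrons appear.

Put $k=200\cdot6^d$. For a large integer $N$ put $q=N^{-1/10}$ and $\Gamma=N^{1/100}$. A \emph{circuit} consists of disjoint finite sets $X_t$, $t\in\Z/N\Z$, called layers; bijections $\iota_t:X_t\to X_{t+1}$; and for each $t$ a finite list of pairs of points of $X_t$, called \emph{gates}. Each gate \emph{fires} with probability $q$, independently. This defines a random permutation $\pi$ of $X=\bigcup X_t$: on $X_t$ perform the transpositions which fired, in the order of the list, and then apply $\iota_t$.

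Let $S\subset X$ be a set, whose elements we call \emph{pins}. A cycle of $\pi$ is \emph{free} if it misses $S$. Points on free cycles are free, and the other points are \emph{anchored}. Let $\alpha_S$ be the number of free cycles, and let $\PP_S$ be the law of the gates weighted by $2^{\alpha_S}$ and normalised. For $S=\emptyset$ this is T\'oth's weighting. In general it corresponds to conditioning the spins in $S$ to point up, and the anchored points are those which contribute to the magnetisation.

Now give every point a position in $\Z^d$. The \emph{cell} $c=(z,t)$ consists of the points of $X_t$ at position $z$, and $c^{(r)}$ consists of the points of $X_t$ at distance at most $r$ from $z$. A \emph{trajectory} of layer $t$ is the sequence of points visited by a point of $X_t$, for some choice of the gates that fire, as we go through the list and then apply $\iota_t$. The cell $c$ is \emph{local} if every trajectory of layer $t$ which meets $c^{(3)}$ has a set of positions of diameter at most $1$. It is \emph{mixing} if
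\begin{enumerate}[(i)]
\item at most $\Gamma$ gates meet $c^{(4)}$, and each of the $3^d$ cells forming $c^{(1)}$ has at least $k$ points;
\item the list of layer $t$ can be cut into $k$ consecutive parts, each of which contains the edges of a $k$-connected graph whose vertex set lies between $c^{(2)}$ and $c^{(3)}$.
\end{enumerate}
Finally, the \emph{column} $y\in\Z^d$ consists of all the cells $(z,t)$ with $\lfloor z/N\rfloor=y$.

\begin{defn}\label{def:defects}
A \emph{circuit with defects} is a circuit with positions, together with a set $\partial\subset X$ and a finite set $\cD$ of columns, such that
\begin{enumerate}[(a)]
\item every cell has at most $\Gamma$ points;
\item every cell $c$ outside $\cD$ is local, and either it is mixing or $c^{(1)}\subset\partial$;
\item the columns of the two ends of any trajectory are joined by a path of columns whose inner vertices, if there are any, belong to $\cD$.
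\end{enumerate}
\end{defn}

Clause (c) only says that a long jump leaves a trail of defects. Otherwise the circuit may do anything inside $\cD$.

\begin{thm}\label{thm:circuit}
Let $d\ge3$ and $N\ge N_0(d)$. Consider a random circuit with defects such that, for every finite set $\cS$ of columns, the probability that $\cS\subset\cD$ is at most $\exp(-|\cS|\log^2N)$. Fix a column. Then with probability at least $1-1/N$, every point $u$ of this column satisfies
\[
\PP_\partial(u\text{ is free})\le2N^{-2/5}.
\]
\end{thm}

\subsection{The trouble with defects}

We take from \cite{O1,O2} the pins, two algebraic facts about them, and a downward induction on the set of pins. The first fact (lemma \ref{lem:test} is a variant) says that a set is unlikely to be free if, after we pin it, its cycles are unlikely to return to it before meeting another pin. The second (lemma \ref{lem:walk}) says that this return probability can be computed with a random walk on the anchored points. We include proofs of both. The induction hypothesis shows that few points are free, so the walk escapes, so again few points are free.

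It is tempting to run this induction only for points away from the defects. This fails. To show that $u$ is unlikely to be free one needs the same bound on a whole neighbourhood of $u$, since otherwise free cycles could trap the walk and carry it back to $u$. Inside a defect the bound may be false. So the region where it is known shrinks at every step, and the number of steps is unbounded.

Our way out is to pin the defects near $u$, after which they are harmless, and then to remove these pins one at a time. Lemma \ref{lem:unpin} shows that removing a pin $w$ raises the return probability by at most three times the square root of the probability to go from $u$ to $w$. Lemma \ref{lem:hit} shows that the latter decays as a power of the distance. The estimate needs information only at large scales, and this information survives while the defect is partly unpinned.

There is a second idea, in the passage from electrons to circuits. The electrons of a small cube can perform a sequence of moves which exchanges two given spins and changes nothing else. Such sequences are rare, but we will condition on everything except whether they occur. They become the gates.

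\subsection{Recap of notation}

Distances in $\Z^d$ are in the supremum norm, and a \emph{path} makes steps of length at most $1$ in this norm. A graph is $k$-connected if it has more than $k$ vertices and stays connected when fewer than $k$ are deleted. The union of two $k$-connected graphs with $k$ common vertices is $k$-connected. We write $y^+$ for the union of the columns within distance $1$ of $y$.

Constants $C$ may change from line to line. They depend only on $d$ in \S\S\ref{sec:pins}--\ref{sec:induction}, and also on $J$, $V$ and $\mu$ afterwards. We always assume that $N$, or $\beta$, is large enough in terms of these parameters.

\section{The next pin}\label{sec:pins}

In this section the circuit is arbitrary. Since $\alpha_{S\cup A}\le\alpha_S\le\alpha_{S\cup A}+|A|$, we have
\begin{equation}\label{eq:compare}
\PP_S\le2^{|A|}\,\PP_{S\cup A}.
\end{equation}
Changing the state of one gate multiplies $\pi$ by a transposition, and so changes $\alpha_S$ by at most $1$. Hence, given all the other gates, a gate fires with probability at most $2q$, and
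\begin{equation}\label{eq:fire}
\PP_S(l\text{ given gates all fire})\le(2q)^l.
\end{equation}

For $u\in S$ let $\sigma(u)$ be the first pin among $\pi(u),\pi^2(u),\dotsc$. Then $\sigma$ is a permutation of $S$. Put
\[
F_S(u,v)=\PP_S(\sigma(u)=v),\qquad F_S(u,T)=\sum_{v\in T}F_S(u,v).
\]
In two of the proofs below we \emph{refine} the circuit, by inserting a new copy of the layer after every gate. This does not change $\sigma$ or $\alpha_S$. In the refined circuit each gate has two inputs and two outputs, and each point is an input of at most one gate.

A polynomial is \emph{stable} if it does not vanish when all its variables have positive imaginary parts. Identifying two variables, differentiating, and substituting a real number for a variable all produce either a stable polynomial or zero \cite[\S3]{BBL}. If a random set $R$ has a stable generating polynomial, then $\PP(A\subset R)\le\prod_{v\in A}\PP(v\in R)$ for every $A$ \cite[theorem 4.9]{BBL}.

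\begin{lem}[\cite{O1}]\label{lem:stable}
The polynomial $\Phi_S=\EE_S\prod_{u\in S}(\xi_u+\eta_{\sigma(u)})$ is stable.
\end{lem}

\begin{proof}
Refine the circuit. When all points are pins, the polynomial is a product of linear factors and of factors
\[
(1-q)(\xi+\eta)(\xi'+\eta')+q(\xi+\eta')(\xi'+\eta).
\]
If such a factor vanished, the cross ratio of $\xi,\xi',-\eta,-\eta'$ would be negative. The four points would then lie on a circle or a line, with the first two separating the last two. This is impossible when the two pairs are on opposite sides of the real axis.

To remove a pin $v$, set $\xi_v=\eta_v=s$ and take the coefficient of $s$. If $\sigma$ maps $u\mapsto v\mapsto w$ with $u\ne v$, this replaces $(\xi_u+\eta_v)(\xi_v+\eta_w)$ by $\xi_u+\eta_w$. If $\sigma(v)=v$ it replaces $\xi_v+\eta_v$ by $2$, the weight of the new free cycle. So it turns $\Phi_S$ into a positive multiple of $\Phi_{S\setminus\{v\}}$, and it preserves stability.
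\end{proof}

The case $A=\emptyset$ of the next lemma is, up to the constants, the pin test of \cite{O1}.

\begin{lem}\label{lem:test}
Let $T$ be disjoint from $S\cup A$, with $|T|\ge2|A|$. Suppose that $F_{S\cup A\cup T}(u,T)\le r\le\frac16$ for all $u\in T$. Then
\[
\PP_S(\text{all points of }T\text{ are free})\le(50r)^{|T|/2}.
\]
\end{lem}

\begin{proof}
Let $\sigma$ refer to the pins $S'=S\cup A\cup T$. If the cycles through $T$ miss $S$ then $\sigma(T)\subset T\cup A$, so $|\sigma(T)\cap T|\ge l$, where $l=|T|-|A|\ge|T|/2$. Differentiating $\Phi_{S'}$ in the $\xi_u$ with $u\notin T$ and setting the other $\xi_u$ to zero gives the generating polynomial of $\sigma(T)$, which is therefore stable. Since $\sum_{v\in T}\PP_{S'}(v\in\sigma(T))\le r|T|$, a sum over the subsets of $T$ of size $l$ gives
\[
\PP_{S'}(|\sigma(T)\cap T|\ge l)\le\frac{(r|T|)^l}{l!}\le(2er)^{|T|/2}.
\]
By (\ref{eq:compare}), passing to $\PP_S$ costs a factor $2^{|A|+|T|}\le8^{|T|/2}$.
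\end{proof}

\begin{lem}\label{lem:unpin}
Let $w\in S$, $S'=S\setminus\{w\}$, $u\in S'$ and $T\subset S'$. Then
\[
F_{S'}(u,T)\le F_S(u,T)+3\sqrt{F_S(u,w)}.
\]
\end{lem}

\begin{proof}
Abbreviate $F_{uv}=F_S(u,v)$. Removing $w$ doubles the weight when $\sigma(w)=w$, and leaves it unchanged otherwise. Hence for $v\in S'$
\begin{equation}\label{eq:remove}
(1+F_{ww})F_{S'}(u,v)=F_{uv}+P_v,\qquad P_v=\PP_S\big(\sigma(\{u,w\})=\{v,w\}\big).
\end{equation}
Differentiate $\Phi_S$ in all the $\xi$ except $\xi_u$ and $\xi_w$. Set $\eta_v=1$, $\eta_w=s>0$, and all the other $\eta$ to zero. We get the stable polynomial
\[
\xi_u\xi_w+(F_{uv}+sF_{uw})\xi_w+(F_{wv}+sF_{ww})\xi_u+sP_v.
\]
Every negative number is a product of two numbers in the upper half plane, so stability forces $sP_v\le(F_{uv}+sF_{uw})(F_{wv}+sF_{ww})$. (This is the Rayleigh inequality of \cite{B07}.) Dividing by $s$ and optimising,
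\[
P_v\le F_{uv}F_{ww}+F_{uw}F_{wv}+2\sqrt{F_{uv}F_{wv}F_{uw}F_{ww}}.
\]
Sum over $v\in T$. By Cauchy--Schwarz $\sum_v\sqrt{F_{uv}F_{wv}}\le1$, so $\sum_{v\in T}P_v\le F_S(u,T)F_{ww}+3\sqrt{F_{uw}}$. Now use (\ref{eq:remove}).
\end{proof}

We come to the random walk. Call a gate \emph{live} if no free cycle passes through it. The \emph{exposure} consists of the free points of the refined circuit and the states of the gates which are not live. It determines $\alpha_S$. So, given the exposure, the live gates are independent gates conditioned on creating no further free cycle.

For anchored $u$ and $v$ let $K(u,v)$ be the probability that $u$ is sent to $v$ when the live gates are sampled again, \emph{without} this conditioning, and the other gates are kept. The matrix $K$ is doubly stochastic, and $K(u,\pi(u))>0$. Fix $w\in S$. Let $\varphi(u)$ be the indicator that the first pin among $u,\pi(u),\pi^2(u),\dotsc$ is $w$, and let
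\begin{equation}\label{eq:g}
g(u)=\EE_S(\varphi(u)\,|\,\text{exposure}).
\end{equation}
The following identity was proved in \cite{O1} using determinants. We give a switching proof.

\begin{lem}\label{lem:walk}
We have $g=Kg$ at anchored points outside $S$, and $F_S(u,w)=\EE_S\,Kg(u)$ for $u\in S$. Moreover
\begin{equation}\label{eq:energy}
\sum_{u,v}K(u,v)(g(u)-g(v))^2\le2.
\end{equation}
\end{lem}

\begin{proof}
Refine the circuit. Take a live gate which, if it does not fire, sends its inputs $u,v$ to $u',v'$ respectively. We claim that
\begin{equation}\label{eq:switch}
\EE_S(\varphi(\pi(u))\,|\,\text{exposure})=(1-q)g(u')+qg(v').
\end{equation}
Condition also on all the other gates, and follow $u'$ and $v'$ until they first meet $S\cup\{u,v\}$. These two routes do not depend on our gate.

Suppose that both routes end in $S$. Then neither state of the gate creates a free cycle, so the gate fires with probability $q$, and $\varphi(u')$ and $\varphi(v')$ do not depend on its state. Suppose instead that the route from $u'$, say, ends at an input which is not a pin. The gate cannot send this input to $u'$, as that would close a free cycle. So it sends it to $v'$, and then $\varphi(u')=\varphi(v')$. In both cases the conditional mean of $\varphi(\pi(u))$ is $(1-q)\varphi(u')+q\varphi(v')$, which proves (\ref{eq:switch}).

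At an anchored point which is not an input of a live gate, $\pi(u)$ is determined by the exposure. Further, $\varphi(u)=\varphi(\pi(u))$ for $u\notin S$. Going through the list of gates we get, in the original circuit, $\EE_S(\varphi(\pi(u))\,|\,\text{exposure})=Kg(u)$ for every anchored $u$. This gives the first two claims. Since $K$ is doubly stochastic, the sum in (\ref{eq:energy}) equals $2\sum_ug(u)(g-Kg)(u)=2(1-Kg(w))$.
\end{proof}

\section{Boxes and clusters}\label{sec:boxes}

This section is about the lattice of columns only. Let $b\ge\max(4^8,2^{d+3})$ be a large integer depending on $d$, to be fixed in lemma \ref{lem:average}. A \emph{box} of level $n\ge0$ is a set of columns of the form $b^n(y+[0,1)^d)$, $y\in\Z^d$. Its \emph{children} are the $b^d$ boxes of level $n-1$ inside it. Two boxes of the same level are \emph{adjacent} if they share a face. Let $Q_n(y)$ be the box of level $n$ containing $y$.

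In the next two lemmas some boxes are declared \emph{blocked}, and every unblocked box has at most two blocked children. A column $y$ is \emph{clear} if no $Q_n(y)$, $n\ge0$, is blocked.

\begin{lem}\label{lem:average}
Let $G$ be a finitely supported function on the columns, let $D\ge0$, and write $D(Q)=\sum_{y\in Q}D(y)$. Suppose that $|G(y)-G(y')|^2\le D(y)+D(y')$ for adjacent unblocked columns. Then for every clear $y$
\[
|G(y)|\le C\sum_{n\ge0}8^{-n}\sqrt{D(Q_n(y))}.
\]
\end{lem}

\begin{proof}
For an unblocked box $Q$ define $G(Q)$ recursively as the mean of $G$ over its unblocked children. We show by induction that
\begin{equation}\label{eq:adjacent}
|G(Q)-G(Q')|\le8^{-n}\sqrt{D(Q\cup Q')}
\end{equation}
for adjacent unblocked boxes of level $n$. Let $Q$ and $Q'$ have level $n+1$, and let $\Sigma$ be the sum of $|G(P)-G(P')|$ over the adjacent pairs among their unblocked children. By Cauchy--Schwarz,
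\[
\Sigma\le2d\,b^{d/2}8^{-n}\sqrt{D(Q\cup Q')}.
\]
A cube of dimension at least $3$ stays connected when two vertices are removed. So the unblocked children form a connected graph, and any two values of $G$ on them differ by at most $\Sigma$.

Arrange the children in $b^{d-1}$ rows running through both boxes. At most four rows contain a blocked child. The means of $G$ over the other rows, in $Q$ and in $Q'$, differ by at most $\Sigma/(b^{d-1}-4)$. They differ from $G(Q)$ and $G(Q')$, respectively, by at most $4b\Sigma/(b^d-2)$. Hence
\[
|G(Q)-G(Q')|\le Cb^{1-d/2}8^{-n}\sqrt{D(Q\cup Q')}
\]
with $C$ independent of $b$. As $d\ge3$, we may fix $b$ so that (\ref{eq:adjacent}) follows.

The same bound on the oscillation, inside one box, gives
\[
|G(Q_n(y))-G(Q_{n+1}(y))|\le C8^{-n}\sqrt{D(Q_{n+1}(y))}.
\]
Sum over $n$, and note that $G(Q_n(y))\to0$ because $G$ is finitely supported.
\end{proof}

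Let $\cG(y,m)$ be the statement that no box of level at least $3m/4$ within distance $b^m$ of $y$ is blocked.

\begin{lem}\label{lem:path}
Let $m\ge8$ and $n=\lceil3m/4\rceil$, and assume $\cG(y,m)$. Then every path from $y$ to distance $b^m$ contains at least $b^{m-n}/3$ clear columns which are within distance $b^m$ of $y$ and lie in distinct boxes of level $n$.
\end{lem}

\begin{proof}
We first claim that a path of diameter at least $b^l$, $l\ge1$, which is covered by unblocked boxes of level $l$, has a subpath of diameter at least $b^{l-1}$ covered by unblocked boxes of level $l-1$. We may assume that the diameter is exactly $b^l$. Then the path meets at most $2^d$ boxes of level $l$, which have at most $2^{d+1}$ blocked children. In a coordinate which realises the diameter, the path crosses at least $b-1$ slabs of boxes of level $l-1$. Two consecutive slabs contain none of these blocked children, and a crossing of these two slabs is the required subpath.

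Our path crosses each annulus $\{y':3ib^n\le|y'-y|\le(3i+1)b^n\}$ with $i\ge0$ and $3i+1\le b^{m-n}$. Applying the claim $n$ times, we find a clear column in each of them.
\end{proof}

We now group the defects into well separated clusters, in the manner of Fr\"ohlich and Spencer \cite{FS82}. Put
\[
a=\lceil(2d+10)\log_2N\rceil,\qquad m_j=\lceil a(3/2)^j\rceil.
\]
A set of columns has \emph{class} $j$ if its size is in $[2^j,2^{j+1})$. Start from the partition of $\cD$ into singletons. As long as there are two sets at distance at most $b^{4m_j}$, where $j$ is the class of the smaller one, merge the first such pair in some fixed order. The final sets are the \emph{clusters}. Thus distinct clusters of classes $j\le j'$ are at distance larger than $b^{4m_j}$.

For a cluster $Y$ let $\bar Y$ be the set of all points in columns within distance $1$ of $Y$. These sets are disjoint, and
\begin{equation}\label{eq:Ybar}
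|\bar Y|\le3^dN^{d+1}\Gamma|Y|\le N^{d+2}|Y|.
\end{equation}
Given a set of pins $E$, call $Y$ \emph{active} if $\bar Y\not\subset E$. A column is \emph{regular} for $E$ if, for every $j$, its distance from every active cluster of class $j$ is larger than $2b^{m_j}$.

\begin{lem}\label{lem:regular}
Under the hypothesis of theorem \ref{thm:circuit}, with probability at least $1-1/N$ a given column is regular for all $E$.
\end{lem}

\begin{proof}
Consider a cluster of size $s$. Record each merge by an edge between two closest columns of the merged sets, labelled by the $m_j$ that was used. This gives a spanning tree of the cluster. At most $s2^{-j}$ merges join two sets of size at least $2^j$, so the labels add up to at most $8as$.

Given the root, there are at most $4^s$ shapes for the tree, $2^{8as}$ sequences of labels, and $3^{ds}b^{32das}$ choices for the displacements along the edges. If the cluster makes our column irregular, we may take the root within distance $2b^{2as}$ of that column. So the probability of irregularity is at most $\sum_{s\ge1}\exp(Cas-s\log^2N)\le1/N$.
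\end{proof}

Given the pins, call a column \emph{dirty} if it is within distance $3b^{m_j}$ of an active cluster of class $j$, for some $j$. A box of positive level is dirty if at least two of its children are. A cluster of class $j$ is \emph{near} $y$ if it is within distance $b^{3m_j}$ of $y$. At most one cluster of each class is near $y$.

\begin{lem}\label{lem:dirty}
Suppose that no active cluster of class at least $j$ is near $y$. Let $m\ge m_j$, or $m\ge0$ if $j=0$. Then no box of level at least $3m/4$ within distance $b^m$ of $y$ is dirty.
\end{lem}

\begin{proof}
Put $n_i=\lceil3m_i/4\rceil$. We claim that a dirty box of level at least $n_i$ contains a column made dirty by a cluster of class at least $i$. For $i=0$ this is true of every dirty box. Assume the claim for $i$, and let $Q$ violate it for $i+1$. We may assume that $Q$ has level $n_{i+1}$. It contains $2^{n_{i+1}-m_i}$ dirty boxes of level $m_i$, and each of them has a column made dirty by a cluster of class exactly $i$. By the separation of the clusters, this is always the same cluster. Hence $2^{n_{i+1}-m_i}\le7^d2^{i+1}$. This is false, since $n_{i+1}-m_i\ge\frac18a(3/2)^i-1$. The claim follows.

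Now let $Q$ be a dirty box of level $n\ge3m/4$ within distance $b^m$ of $y$. Let $i$ be the largest index with $n_i\le n$, or $0$ if there is none. Then $i\ge j$, and $n$ and $m$ are at most $m_{i+1}\le2m_i$. By the claim, some active cluster of class $i'\ge i$ is within distance $b^m+b^n+3b^{m_{i'}}\le b^{3m_{i'}}$ of $y$. This contradicts the assumption.
\end{proof}

\section{The probability to hit a distant pin}\label{sec:hit}

Fix a circuit with defects and pins $S\supset\partial$. Let $Y$ be a cluster or the empty set; in the application it is the cluster whose pins are being removed. A mixing cell $c$ outside $\cD$ is \emph{crowded} if $c^{(4)}$ contains at least $k$ free points, or if at least $k$ of the gates meeting $c^{(3)}$ fire.

In this section ``free'' refers to the pins $S$, but ``dirty'' refers to the pins $S\cup\bar Y$. Call a column $y$ \emph{jammed} if it is not dirty, and $y^+$ contains a crowded cell or a column of $Y$. A box of positive level is jammed if at least two of its children are. We declare a box blocked if it is dirty or jammed. An unblocked box then has at most two blocked children, as \S\ref{sec:boxes} requires.

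Fix a pin $w\in S\setminus\partial$ which does not belong to $\bar Y'$ for any cluster $Y'\ne Y$, and let $g$ be as in (\ref{eq:g}). Let $g(c)$ be the maximum of $g$ over the anchored points of the cell $c$, or $0$ if there are none, and let
\[
\cE(c)=\sum_{\text{anchored }u\in c^{(4)}}\ \sum_vK(u,v)(g(u)-g(v))^2.
\]
By (\ref{eq:energy}), $\sum_c\cE(c)\le C$.

\begin{lem}\label{lem:cell}
Let $y$ be an unblocked column and $c$ a cell of $y^+$. If $c$ lies in a column of $\cD$ then $c^{(1)}\subset S\setminus\{w\}$. In all cases, for each of the cells $c'$ forming $c^{(1)}$,
\[
|g(c)-g(c')|\le CN^{0.06}\sqrt{\cE(c)}.
\]
\end{lem}

\begin{proof}
Suppose that $c$ lies in a cluster $Y'$. Then $Y'$ is not active, since $y$ is not dirty, and $Y'\ne Y$, since $y$ is not jammed. So $c^{(1)}\subset\bar Y'\subset S\setminus\{w\}$. In this case, and also when $c^{(1)}\subset\partial$, we have $g(c)=g(c')=0$.

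Otherwise $c$ is local, mixing and not crowded. In particular $c$ and $c'$ contain anchored points. Let $\hat\pi$ be obtained from $\pi$ by preventing all the live gates from firing. In one of the $k$ parts of the list, no gate meeting $c^{(3)}$ fires. Let $A$ be the vertex set of the $k$-connected graph contained in this part. Throughout the part each vertex of $A$ is occupied by a single trajectory of $\hat\pi$. By locality these trajectories stay in $c^{(4)}$ until the end of the list, and they include all those which start in $c^{(1)}$. Fewer than $k$ of them are free. So the anchored ones are connected to each other by live gates.

Let the trajectories starting at $u$ and $u'$ be joined by one of these gates. Under the resampling that defines $K$, the probability that none of the other live gates meeting $c^{(4)}$ fires is at least $1-\Gamma q\ge\frac12$. Hence both $K(u,\hat\pi(u'))$ and $K(u',\hat\pi(u'))$ are at least $q/2$, and
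\[
|g(u)-g(u')|\le2\sqrt{2\cE(c)/q}.
\]
Any two anchored points of $c^{(1)}$ are joined by a chain of at most $|A|\le7^d\Gamma$ such pairs. Since $\Gamma q^{-1/2}=N^{0.06}$, we are done.
\end{proof}

\begin{lem}\label{lem:hit}
Let $u\in S$ lie in a column $y\notin\cD$. Suppose that either
\begin{enumerate}[(i)]
\item $m=0$, and $w$ is in the layer of $u$ or outside $y^+$; or
\item $m\ge8$, and the column of $w$ is at distance larger than $b^m+1$ from $y$.
\end{enumerate}
Then
\[
F_S(u,w)\le CN^{-0.44}4^{-m}+\PP_S\big(\cG(y,m)\text{ fails}\big).
\]
\end{lem}

\begin{proof}
By lemma \ref{lem:walk} it is enough to show that $\cG(y,m)$ implies $Kg(u)\le CN^{-0.44}4^{-m}$.

For a column $x$ let $g_t(x)$ be the maximum of $g(c)$, and $D_t(x)$ the sum of $\cE(c)$, over the cells of $x^+$ in layer $t$. Put
\[
G(x)=\frac1N\sum_tg_t(x),\qquad D(x)=\sum_tD_t(x).
\]
Then $\sum_xD(x)\le C$. The effective resistance between any two vertices of a cube in $\Z^d$, $d\ge3$, is bounded by a constant \cite[chapter 2]{LP}. So by lemma \ref{lem:cell}, if $x$ is unblocked, the values of $g(c)$ on the cells of $x^+$ in layer $t$ differ by at most $CN^{0.06}\sqrt{D_t(x)}$. For adjacent unblocked columns $x$ and $x'$ the sets $x^+$ and $x'^+$ overlap, and averaging over $t$ gives
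\[
|G(x)-G(x')|\le CN^{-0.44}\sqrt{D(x)+D(x')}.
\]
Lemma \ref{lem:average} now shows that for every clear column $x$
\begin{equation}\label{eq:clear}
G(x)\le CN^{-0.44}\sum_{l\ge0}8^{-l}\sqrt{D(Q_l(x))}.
\end{equation}

Next let $v$ be an anchored point in an unblocked column $x\notin\cD$, and suppose that $w$ is in the layer of $v$ or outside $x^+$. We claim that
\begin{equation}\label{eq:smooth}
Kg(v)\le2G(x).
\end{equation}
Run the Markov chain $K$ from $v$, and stop it at its first visit to $S$ after time $0$. By lemma \ref{lem:walk}, the mean of $g$ at any time $i\ge1$ is $Kg(v)$. By lemma \ref{lem:cell}, every point of $x^+$ which is not a pin lies in a local cell. So for $1\le i\le N-1$ the stopped chain is in $x^+$, and it is not at $w$. If it has stopped then $g=0$. If not, then $g\le g_{t+i}(x)$, where $t$ is the layer of $v$. Averaging over $i$ gives (\ref{eq:smooth}).

In case (i) the column $y$ is clear, and the lemma follows from (\ref{eq:clear}) and (\ref{eq:smooth}).

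In case (ii) let $\theta=Kg(u)$, which we may assume to be positive. We claim that there is a sequence $u=u_0,u_1,\dotsc,u_r=w$ of possible steps of $K$ with $g(u_i)\ge\theta$ for $i\ge1$. Indeed, the set of points reachable by such sequences in at least one step is not empty. If it does not contain $w$ then it contains no pin. The points where $g$ attains its maximum on this set are then closed under the steps of $K$, since $g=Kg$ there. So they are closed under $\pi$, which is absurd, as they are anchored. Stop the sequence at its first visit to $w$. Then $u_1,\dotsc,u_{r-1}$ are not pins, and $Kg(u_i)\ge\theta$ for all $i<r$.

Use clause (c) of definition \ref{def:defects} to complete the columns of the $u_i$ to a path. No column needs to be inserted at the first step, as the cell of $u$ is local. The columns inserted after a later $u_i$ lie in a single cluster $Y'$, and $u_i\in\bar Y'\setminus S$. So $Y'$ is active or equal to $Y$, and the inserted columns are blocked.

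Put $n=\lceil3m/4\rceil$. By lemma \ref{lem:path} the path contains a clear column $x$, within distance $b^m$ of $y$, with $D(Q_n(x))\le Cb^{n-m}$. This column contains one of $u_0,\dotsc,u_{r-1}$. It is not in $\cD$, by lemma \ref{lem:cell}, and $w\notin x^+$. So (\ref{eq:clear}) and (\ref{eq:smooth}) give
\[
\theta\le CN^{-0.44}\big(b^{(n-m)/2}+8^{-n}\big)\le CN^{-0.44}4^{-m},
\]
where we used $b\ge4^8$.
\end{proof}

\section{Proof of theorem \ref{thm:circuit}}\label{sec:induction}

Fix a circuit with defects. Call $T\subset X$ \emph{sparse} if every box of level $n$ contains at most $5^dk2^n$ of its points, and any two of its points whose columns are within distance $1$ lie in the same layer. We will prove the following statement.
\begin{quote}
Let $E\supset\partial$. Let $T$ be sparse, disjoint from $E$, and contained in columns which are regular for $E$. Then for all $u\in T$
\end{quote}
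\begin{equation}\label{eq:claim}
F_{E\cup T}(u,T)\le N^{-2/5}.
\end{equation}
The theorem follows from it. Indeed, points of $\partial$ are never free, and for any other point $u$ of a regular column (\ref{eq:compare}) gives
\[
\PP_\partial(u\text{ is free})\le2F_{\partial\cup\{u\}}(u,u)\le2N^{-2/5}.
\]
The given column is regular with probability at least $1-1/N$, by lemma \ref{lem:regular}.

We use downward induction on $E$. For $E=X$ there is nothing to prove. So fix $E$, $T$ and $u\in T$, and assume the statement for all strictly larger sets of pins. Let $y$ be the column of $u$. Note that $T$ meets none of the sets $\bar Y$: it is far from the clusters which are active for $E$, and for the other clusters $\bar Y\subset E$.

\subsection*{Jammed boxes are rare}
Let $S\supset E\cup T$, let $Y$ be a cluster or empty, and use the terminology of \S\ref{sec:hit}. We claim that for a box $Q$ of level $n$
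\begin{equation}\label{eq:jam}
2^n\ge N^{d+2}|Y|\implies\PP_S(Q\text{ is jammed})\le N^{-2^n}.
\end{equation}
This is a count of binary trees, as in \cite{R15}. Choosing two jammed children repeatedly, we find $2^n$ jammed columns in $Q$, with at most $2^l$ of them in any box of level $l$. There are at most $b^{2d2^n}$ sets of columns that can arise in this way. Discard the columns within distance $3$ of $Y$, of which there are at most $7^d|Y|\le2^{n-1}$. Each remaining column $x$ has a crowded cell in $x^+$. Among these columns there are $s\ge2^n/(4\cdot6^d)$ which are congruent modulo $6$ and whose cells are crowded for the same one of the two possible reasons. Altogether there are at most $C^{2^n}$ choices for these columns and for the reason, and then at most $(3^dN^{d+1})^s$ choices for the cells.

If the reason is that gates fire, choose $k$ of them for each cell. By (\ref{eq:fire}) the total probability for the given cells is at most $(2\Gamma q)^{ks}\le N^{-0.08ks}$.

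If the reason is that points are free, choose $k$ of them for each cell, in one of at most $(9^d\Gamma)^{ks}$ ways. They form a set $T'$ disjoint from $S$. The points chosen for $x$ lie in one layer and within two columns of $x$. Hence $T'$ is sparse and disjoint from $\bar Y$. As jammed columns are not dirty, $T'$ lies in columns regular for $S\cup\bar Y$. So the induction hypothesis applies to $S\cup\bar Y$ and $T'$. By (\ref{eq:Ybar}) we have $|T'|=ks\ge50\cdot2^n\ge2|\bar Y|$, and we may use lemma \ref{lem:test} with $A=\bar Y$. The total probability for the given cells is at most $(9^d\Gamma)^{ks}(50N^{-2/5})^{ks/2}\le N^{-0.08ks}$.

Since $0.08k=16\cdot6^d$, in both cases the sum over the cells is at most $N^{-8\cdot6^ds}\le N^{-2\cdot2^n}$. This proves (\ref{eq:jam}).

At most $(3b^m)^d$ boxes of each level are within distance $b^m$ of $y$. So if $2^{3m/4}\ge N^{d+2}|Y|$, and none of the boxes in the definition of $\cG(y,m)$ is dirty, then
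\[
\PP_S(\cG(y,m)\text{ fails})\le\sum_{n\ge3m/4}(3b^m)^dN^{-2^n}\le N^{-1/2}4^{-m}.
\]
Under these two conditions the conclusion of lemma \ref{lem:hit} becomes
\begin{equation}\label{eq:decay}
F_S(u,w)\le CN^{-0.44}4^{-m}.
\end{equation}

\subsection*{Pinning the near clusters}
Let $S_1$ be the union of $E\cup T$ with the sets $\bar Y$ for all the clusters $Y$ near $y$. We apply the above with $S=S_1$ and $Y=\emptyset$. No active cluster is near $y$, so by lemma \ref{lem:dirty} there are no dirty boxes to consider, for any $m\ge0$.

For the at most $C$ points $w\in T$ within $b^8+1$ columns of $y$, use (\ref{eq:decay}) with $m=0$. This is allowed because $T$ is sparse. For each $m\ge8$ at most $C2^m$ points of $T$ have their columns at a distance in $(b^m+1,b^{m+1}+1]$ from $y$, and for them we use (\ref{eq:decay}) with this $m$. Summing,
\begin{equation}\label{eq:pinned}
F_{S_1}(u,T)\le CN^{-0.44}.
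\end{equation}

\subsection*{Removing the pins}
We now remove the points of $S_1\setminus(E\cup T)$ one at a time, going through the near clusters in increasing order of class. Suppose that the current set of pins is $S$, and that we are about to remove $w\in\bar Y$, where $Y$ has class $j$.

Since $w\notin E$, the cluster $Y$ is active for $E$. As $y$ is regular for $E$, the column of $w$ is at distance larger than $b^{m_j}+1$ from $y$. The near clusters of class larger than $j$ are still pinned, so no near cluster of class at least $j$ is active for $S\cup\bar Y$, and lemma \ref{lem:dirty} applies with $m=m_j$. Finally $m_j\ge a+aj/2$, so $2^{3m_j/4}\ge N^{d+2}|Y|$. Therefore (\ref{eq:decay}) holds, and it gives $F_S(u,w)\le4^{-m_j}$.

By lemma \ref{lem:unpin}, removing $w$ raises $F_S(u,T)$ by at most $3\cdot2^{-m_j}$. There is at most one near cluster of each class. With (\ref{eq:Ybar}) and (\ref{eq:pinned}) we get
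\[
F_{E\cup T}(u,T)\le CN^{-0.44}+\sum_{j\ge0}3N^{d+2}2^{j+1}2^{-m_j}\le N^{-2/5}.
\]
This is (\ref{eq:claim}), and the induction is complete.\qed

\section{The histories}\label{sec:histories}

We return to the electrons. A \emph{line} is a maximal set of orbitals of the form $\{(x+re_i,i):r\in\Z\}$, and a \emph{bond} is a pair of consecutive orbitals on a line. Order the orbitals line by line, each line in its natural order. This identifies our space with a tensor product of copies of $\mathbb C^3$, one for each orbital, with basis $0,\uparrow,\downarrow$. As observed in \cite{LLW14}, no fermionic signs remain, because an electron which hops passes no other electron in this order, and the spin operators act inside single orbitals.

On two occupied orbitals, $2\mathbf S\cdot\mathbf S'+\frac12$ is the operator which exchanges the spins. Hence
\[
-H=\sum_{\text{bonds}}A_{\text{bond}}+\sum_{\text{pairs}}A_{\text{pair}}-U,\qquad
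U=(V+J/2)\sum_x\sum_{i<j}n_{xi}n_{xj}-\mu\cN.
\]
Here $A_{\text{bond}}$ moves an electron across the bond to a vacant orbital, and has norm $1$. The second sum is over pairs of orbitals at one site, and $A_{\text{pair}}$ is $J/2$ times the exchange if both are occupied, and zero otherwise.

A \emph{history} $\omega$ consists of a set of occupied orbitals at time $0$ and finitely many \emph{moves} at times in $(0,\beta)$, after which the same orbitals are occupied again. A move is either a \emph{hop} across a bond or a \emph{link}, which exchanges two electrons at one site. Following an electron through hops and links gives a \emph{strand}. The strands define a permutation of the orbitals occupied at time $0$. Give a history the weight
\[
(J/2)^{\#\text{links}}\exp\Big(-\int_0^\beta U\,ds\Big)
\]
with respect to Lebesgue measure on the times of its moves, and call the resulting measure $\nu$. Expand the exponential of $-\beta(H-hM)$ around its diagonal part, and sum over the spins, which must be constant on each cycle $\gamma$ of the permutation. As in \cite{AL90,Toth} we get
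\begin{equation}\label{eq:cycles}
\Tr e^{-\beta(H-hM)}=\int\prod_\gamma2\cosh(\beta h|\gamma|)\,d\nu.
\end{equation}
So $\mathbf P=2^\alpha\nu/Z$ is a probability measure, where $\alpha$ is the number of cycles.

\begin{lem}\label{lem:moves}
Fix $r$ bonds or pairs, not necessarily distinct, and a measurable set $I\subset[0,\beta]^r$. The expected number of $r$-tuples of distinct moves at these places, with times in $I$, is at most $C^r$ times the volume of $I$.
\end{lem}

\begin{proof}
By the same expansion, the density of such tuples at times $s_1<\dotsb<s_r$ is
\[
Z^{-1}\Tr\big(e^{-(\beta-s_r)H}A_r\dotsm e^{-(s_2-s_1)H}A_1e^{-s_1H}\big),
\]
where the $A_i$ are the corresponding operators. By H\"older's inequality for traces this is at most $\prod\|A_i\|$.
\end{proof}

We now fix the scales. Put
\[
R=\lfloor(\log\beta)^{1/(3d)}\rfloor,\quad\tau=\lceil\log^3\beta\rceil,\quad\ell=4R\tau^2,\quad N=\lfloor\beta/(3^dk\tau)\rfloor.
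\]
Divide $[0,\beta]$ evenly into $N$ \emph{windows}, each window into $k$ \emph{parts}, each part into $3^d$ \emph{stages}, each stage into $\tau$ \emph{units}, and each unit into $\ell^{d+2}$ \emph{slots}. The length $\Delta$ of a unit is between $1$ and $2$.

A \emph{segment} is a set of $R$ consecutive orbitals on a line. Its \emph{end bonds} are the at most two bonds leaving it. It is \emph{frozen} if it has at most $\sqrt R$ electrons or at most $\sqrt R$ vacancies. The next lemma is the only place where the bound on $m^*$ uses (\ref{eq:condition}). Write $e_0$ for the left side of (\ref{eq:condition}) and $e_1$ for its right side.

\begin{lem}\label{lem:frozen}
For each unit $i$ let $\cS_i$ be a set of segments at mutual distances at least $2$. The probability that, for all $i$, all segments of $\cS_i$ are frozen throughout unit $i$ is at most $\exp(-\frac14(e_1-e_0)R\sum_i|\cS_i|)$.
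\end{lem}

\begin{proof}
Put $\lambda=\frac12(e_1-e_0)R$, and let $\Pi_i$ be the projection on the states in which all segments of $\cS_i$ are frozen. Since $\Pi_i$ depends only on the occupation numbers, it can be added to $U$ in the expansion. So by Markov's inequality the probability is at most
\[
e^{-\lambda\Delta\sum|\cS_i|}\,\frac1Z\Tr\prod_ie^{-\Delta(H-\lambda|\cS_i|\Pi_i)}
\le e^{-\lambda\Delta\sum|\cS_i|}\prod_i\Big(\frac1Z\Tr e^{-\beta(H-\lambda|\cS_i|\Pi_i)}\Big)^{\Delta/\beta},
\]
where we used H\"older's inequality again. It is thus enough to show, for one set of $s\ge1$ segments and its projection $\Pi$, that
\begin{equation}\label{eq:oneunit}
\Tr e^{-\beta(H-\lambda s\Pi)}\le e^{5\beta s}Z.
\end{equation}

Let $H'$ be $H$ without the hopping across the end bonds. Then $\|H-H'\|\le2s$, and $H'$ commutes with $\Pi$. Let $H''$ consist of the terms of $H'$ which involve no orbital of the segments, regarded as an operator on the other orbitals.

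If a segment has $n$ electrons, the hopping inside it has norm at most $2\min(n,R-n)$. The terms with $J$ in the definition of $H$ are nonnegative operators, and the remaining terms involving the segment are at least $(W_--\mu)n$. So on the range of $\Pi$ we have $H'\ge H''+s(Re_1-C\sqrt R)$, and
\[
\Tr\Pi e^{-\beta H'}\le3^{Rs}e^{-\beta s(Re_1-C\sqrt R)}\Tr e^{-\beta H''}.
\]

For a bound in the other direction, put each segment in the ground state of free spinless fermions at chemical potential $\mu-W_+$, with all spins up or all spins down, each with probability $\frac12$. The mean spin in each orbital is zero. So averaging over this state turns the interaction of an orbital $(x,i)$ of the segment with $(x,j)$ into $(V+J/4)\langle n_{xi}\rangle n_{xj}$, and turns $H'$ into an operator which is at most $H''+s(Re_0+C)$. By the Gibbs variational principle
\[
\Tr e^{-\beta H'}\ge e^{-\beta s(Re_0+C)}\Tr e^{-\beta H''}.
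\]
Together these give $e^{\beta\lambda s}\Tr\Pi e^{-\beta H'}\le\Tr e^{-\beta H'}$, and so $\Tr e^{-\beta(H'-\lambda s\Pi)}\le2\Tr e^{-\beta H'}$. Restoring the end bonds on both sides costs a factor $e^{4\beta s}$, and (\ref{eq:oneunit}) follows.
\end{proof}

\section{The gates}\label{sec:gates}

The following is a quantitative form of the connectivity property behind the ground state theorem of \cite{LLW14}.

\begin{lem}\label{lem:swap}
Suppose that in a cube of side $2R$ every line has an electron and a vacancy. Then any two electrons in the cube can be exchanged, with all the others returned to their places, by at most $R^{d+3}$ moves inside the cube.
\end{lem}

\begin{proof}
Say that two electrons on different lines are in contact if hops can bring them to the same site. They can then be exchanged in $CR^2$ moves: bring them together, make a link, and reverse the hops.

On a line with $v\ge1$ vacancies the $i$th electron can reach the positions $i,\dotsc,i+v$. So every position is reached by some electron, and any two consecutive electrons reach a common position. It follows that any two crossing lines contain a pair in contact, and that two consecutive electrons are both in contact with one electron of a crossing line. Hence the graph of contacts is connected. It has at most $CR^d$ vertices, so every transposition is a product of at most $CR^d$ transpositions along its edges.
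\end{proof}

A \emph{block} is a cube $\ell v+[0,2\ell)^d$, $v\in\Z^d$, contained in $\Lambda$. Its colour is $v$ modulo $3$. In each part of each window, assign one of the $3^d$ stages to each colour. Blocks which share a stage are at distance larger than $\ell$. A block is \emph{mobile} if every segment inside it has an electron and a vacancy.

The \emph{tiles} of a block are the cubes $Rv+[0,2R)^d$ inside it. Divide each slot of each stage of the block into equal subintervals, one for every pair of orbitals which lie in a common tile. Their length $\delta$ is at least $(\log\beta)^{-C}$. For every mobile occupation pattern of the block, and every such pair which is occupied, fix a sequence of $r\le R^{d+3}\le(\log\beta)^{2/3}$ moves as in lemma \ref{lem:swap}.

Suppose that in some history nothing happens in the block during the subinterval of this pair. Insert the fixed sequence during the first $\delta'\le\delta$ of the subinterval, and integrate over the times of its moves. The weight is multiplied by a factor which depends only on the pattern, the pair and $\delta'$, because $U$ is a sum of terms at single sites. The factor is continuous in $\delta'$ and vanishes at $0$. At $\delta'=\delta$ it is at least
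\[
\frac{(\delta/C)^r}{r!}e^{-CR^d}=\beta^{-o(1)}.
\]
So we may fix $\delta'$ for which it is exactly $q/(1-q)$. We call the fixed sequence, performed within this time, a \emph{swap}.

A slot is \emph{available} for a block if the block is mobile at the start of the slot, and in each subinterval the moves involving sites of the block are either none, or exactly the swap of that subinterval. For each block and each of its stages \emph{select} the first available slot, if there is one. Let $\omega^\circ$ be the history obtained from $\omega$ by deleting all the swaps in the selected slots. Inserting or deleting such swaps does not affect the availability of any slot. So the histories with a given $\omega^\circ$ are obtained from it by inserting an arbitrary subset of the possible swaps in its selected slots.

We now build a circuit from $\omega^\circ$. The layer $X_t$ is the set of orbitals occupied at the start of window $t$. We identify its points with the strands of $\omega^\circ$ during that window, and $\iota_t$ follows each strand to the end of the window. Every possible swap in a selected slot gives a gate, joining the two strands that it would exchange. The gates are listed in the order of time, with ties, which occur only between disjoint gates, broken in a fixed way. Each inserted swap multiplies the weight by $q/(1-q)$, and the cycles of $\omega$ correspond to those of $\pi$. Therefore
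\begin{equation}\label{eq:conditional}
\text{under }\mathbf P\text{, given }\omega^\circ\text{, the set of swaps performed has law }\PP_\emptyset.
\end{equation}

A point of $X_t$ at the site $x$ gets the position $\lfloor x/\ell^2\rfloor$. Let $\Lambda_z^{(r)}$ be the set of $x\in\Z^d$ with $|\lfloor x/\ell^2\rfloor-z|\le r$. Let $\partial$ consist of the points whose position $z$ has $\Lambda_z^{(7)}\not\subset\Lambda$. A \emph{chain} is a sequence of $\ell/4$ hops, at increasing times, along the consecutive steps of a walk in $\Lambda$. Call the cell $(z,t)$ \emph{bad} if, during window $t$,
\begin{enumerate}[(A)]
\item $\omega^\circ$ contains a chain starting in $\Lambda_z^{(6)}$; or
\item some block inside $\Lambda_z^{(6)}$ has no available slot in one of its stages.
\end{enumerate}
Let $\cD$ be the set of columns containing a bad cell.

\begin{lem}\label{lem:iscircuit}
This is a circuit with defects.
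\end{lem}

\begin{proof}
A cell has at most $d\ell^{2d}\le\Gamma$ points, which is clause (a).

Let $c=(z,t)$ be a cell which is not bad. Every strand of $\omega^\circ$ that visits $\Lambda_z^{(5)}$ during the window makes fewer than $\ell/4$ hops in it. A trajectory traces a route in $\Lambda$ which follows strands, and jumps by at most $2R$ at the gates that it uses. As long as it is in $\Lambda_z^{(5)}$, it can use the gates of at most one block in each stage, so it moves by at most $3\ell$ in each stage. Hence a route which meets $\Lambda_z^{(4)}$ has diameter at most $3^{d+1}k\ell$. The strands that it uses start within $\ell/4$ of it. Since $\ell^2$ is much larger than these lengths, $c$ is local.

This also proves clause (c). If a route passes through the sites of a cell which is not bad, its two ends are in equal or neighbouring columns. Otherwise all the columns that it passes through are in $\cD$, and they form a path.

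It remains to show that $c$ is mixing if it is not bad and $c^{(1)}\not\subset\partial$. In this case $\Lambda_z^{(6)}\subset\Lambda$. The gates meeting $c^{(4)}$ come from blocks inside $\Lambda_z^{(5)}$, so there are at most $(\log\beta)^C\le\Gamma$ of them. In a mobile block every cube of side $R$ holds at least $R^{d-1}>k$ electrons. Looking at a block at the centre of each of the cells forming $c^{(1)}$, we see that each of these cells has at least $k$ points.

Fix one of the $k$ parts of the window, and consider the blocks which meet $\Lambda_z^{(2)}$. The gates of one block form a union of complete graphs, one for each tile, and neighbouring tiles share more than $k$ electrons. So they form a $k$-connected graph on the strands which are in the block during its selected slot. Two neighbouring blocks overlap in a box with all sides at least $\ell$. The strands which are in a cube of side $R$ at the centre of the overlap, during the selected slot of one block, stay in the overlap during the whole window. So the two graphs have more than $k$ common vertices, and the union over all our blocks is $k$-connected. Its vertices are in $c^{(3)}$. They include all of $c^{(2)}$, because every strand starting in $\Lambda_z^{(2)}$ starts at distance at least $\ell/2$ from the complement of one of the blocks.
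\end{proof}

\begin{lem}\label{lem:peierls}
For every finite set $\cS$ of columns, $\mathbf P(\cS\subset\cD)\le\exp(-|\cS|\log^2N)$.
\end{lem}

\begin{proof}
Suppose that a block is mobile throughout some unit of a stage, and is involved in fewer than $\ell^{d+2}$ moves during the stage. Then some slot of this unit contains none of these moves, and is available. Further, if a segment is empty or full at some moment of a unit, then either it is frozen throughout the unit or its end bonds carry at least $\sqrt R$ hops in it. So a bad cell $(z,t)$ has one of the following four causes, in $\omega$, during window $t$:
\begin{enumerate}[(1)]
\item a chain starts in $\Lambda_z^{(6)}$;
\item a block inside $\Lambda_z^{(6)}$ is involved in $\ell^{d+2}$ moves during one stage;
\item in each of $\lceil\tau/2\rceil$ units of one stage, some segment in $\Lambda_z^{(6)}$ has at least $\sqrt R$ hops on its end bonds;
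\item in each of $\lceil\tau/2\rceil$ units of one stage, some segment in $\Lambda_z^{(6)}$ is frozen throughout.
\end{enumerate}
We sum over the places, stages and units involved, using lemma \ref{lem:moves} for the first three causes and lemma \ref{lem:frozen} for the last. With $r=\lceil\sqrt R\rceil$, this gives the bounds
\[
\ell^C\frac{(C\tau)^{\ell/4}}{(\ell/4)!},\qquad
\ell^C\frac{(C\ell^d\tau)^{\ell^{d+2}}}{(\ell^{d+2})!},\qquad
C2^\tau\Big(\frac{\ell^CC^r}{r!}\Big)^{\tau/2},\qquad
C2^\tau\big(\ell^Ce^{-R/C}\big)^{\tau/2}.
\]
Each is at most $e^{-\tau}$. Now take $s$ cells in distinct columns which are congruent modulo $2$. The regions involved are far apart, so the same two lemmas bound the probability that all $s$ cells have the same given cause by $e^{-\tau s}$.

If $\cS\subset\cD$ then some $s=\lceil|\cS|/2^{d+2}\rceil$ of its columns are congruent modulo $2$ and contain bad cells with the same cause. Hence
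\[
\mathbf P(\cS\subset\cD)\le4\cdot2^{|\cS|}\big(N^{d+1}e^{-\tau}\big)^s.
\]
Since $\tau\ge\log^3N$, the lemma follows.
\end{proof}

\section{Proof of theorem \ref{thm:main}}

The statements about the density are elementary, and are proved in the appendix. For the magnetisation, the idea is that pinning $\partial$ costs only a surface term, after which almost all the electrons are anchored and gain from the field.

Let $h>0$, and let $\Theta$ be the number of points of $X_0$ on cycles which meet $\partial$. In (\ref{eq:cycles}) use $\cosh x\ge\frac12e^x$ for these cycles and $\cosh x\ge1$ for the others. Writing $\mathbf E$ for the expectation under $\mathbf P$, we get
\[
\frac1Z\Tr e^{-\beta(H-hM)}\ge\mathbf E\big(2^{\alpha_\partial-\alpha}e^{\beta h\Theta}\big).
\]
By (\ref{eq:conditional}), the expectation given $\omega^\circ$ is
\[
\EE_\emptyset\big(2^{\alpha_\partial-\alpha}\big)\,\EE_\partial e^{\beta h\Theta}\ge2^{-|\partial|}\exp(\beta h\,\EE_\partial\Theta).
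\]
We have $|\partial|\le CN\ell^2L^{d-1}$. So Jensen's inequality gives
\begin{equation}\label{eq:pressure}
\log\frac{\Tr e^{-\beta(H-hM)}}Z\ge\beta h\,\mathbf E(\EE_\partial\Theta)-CN\ell^2L^{d-1}.
\end{equation}

By lemmas \ref{lem:iscircuit} and \ref{lem:peierls}, theorem \ref{thm:circuit} applies to our circuit, for every $L$. Each site belongs to a fixed column and holds at most $d$ electrons, and $\mathbf E|X_0|=Z^{-1}\Tr\cN e^{-\beta H}$. Therefore
\[
\mathbf E(\EE_\partial\Theta)\ge\frac1Z\Tr\cN e^{-\beta H}-dL^d\big(2N^{-2/5}+N^{-1}\big).
\]
Insert this in (\ref{eq:pressure}), divide by $\beta hL^d$ and let $L\to\infty$. Since $N\ge\beta/\log^4\beta$, we obtain for every $h>0$
\[
\frac{p(\beta,h)-p(\beta,0)}h\ge\rho(\beta)-3dN^{-2/5}\ge\rho(\beta)-\beta^{-1/3}.
\]
Letting $h\downarrow0$ finishes the proof.\qed

\appendix
\section{The density}

Put every line, independently, in the trial state used in the proof of lemma \ref{lem:frozen}. This shows that the ground state energy is at most $dL^d(e_0+o(1))$ as $L\to\infty$. The entropy of any state is at most $dL^d\log3$, so the mean energy per orbital in the Gibbs state is at most $e_0+\beta^{-1}\log3+o(1)$. On the other hand, as in the same proof,
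\[
H\ge-2\min(\cN,dL^d-\cN)+(W_--\mu)\cN.
\]
Let $x$ be the mean number of electrons per orbital. By Jensen's inequality the mean energy per orbital is at least
\[
-2\min(x,1-x)+(W_--\mu)x\ge e_1-C\min(x,1-x).
\]
Since $e_0<e_1$, we conclude that $x$ is bounded away from $0$ and $1$ for large $\beta$ and $L$. This gives $c\le\rho(\beta)\le d-c$.

Now let $V=0$. The terms with $J$ are nonnegative, and vanish when all the spins are up. The hopping preserves the sequence of spins along each line, and for a fixed sequence it is the Hamiltonian of free spinless fermions. So the ground state energy per site tends to $d\,e(\mu)$, for every $\mu$, and $|p(\beta,0)+d\,e(\mu)|\le d\beta^{-1}\log3$. The pressure in finite volume is convex in $\mu$, and its derivative is the density. As $e$ is differentiable and (\ref{eq:condition}) forces $|\mu|<2$, we get
\[
\rho(\beta)\to-d\,e'(\mu)=\frac d\pi\arccos(-\mu/2).
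\]

\end{document}
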